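# Beyond rigidity: Galois groups of Schubert problems and the growth of Littlewood–Richardson coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Galois group of every Schubert problem on a Grassmannian. It is an iterated wreath product of symmetric groups acting on subsets of fixed size, and all such products occur. We also prove the conjecture of King, Tollu and Toumazet that only finitely many stretched Littlewood–Richardson polynomials $P$ have a given value $P(1)$. We prove their classification for $P(1)=3$ and give a sharp bound for $\deg P$ in terms of $P(1)$. Both theorems rest on one lemma about quiver representations.

## 1. Introduction

A *Schubert problem* on the Grassmannian $\mathrm{Gr}(k,k+r)$ is a list $\boldsymbol\lambda=(\lambda^1,\dots,\lambda^m)$ of partitions in a $k\times r$ rectangle, of total size $kr$. For general flags it has a finite number $c(\boldsymbol\lambda)$ of solutions. When $m=3$ this is a Littlewood–Richardson (LR) coefficient.

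The case $c=1$ is well understood. The honeycomb, or measure, with the given boundary data is rigid [KTW], and the solution can be written explicitly in terms of the flags [BCDLT]. Angiuli and Bercovici [AB] count the extremal components of rigid measures, which govern that construction. We answer the two underlying questions for every $c$: how explicitly can the problem be solved, and how far is it from rigid?

### 1.1 Galois groups

The obstruction to solving a Schubert problem explicitly is its Galois group $\mathrm{Gal}(\boldsymbol\lambda)$. This is the monodromy group of the solutions as the flags vary [Ha].

Vakil [Va] gave a criterion for this group to contain the alternating group. He and Derksen found problems whose group is $\mathfrak S_n^{(s)}$, the symmetric group acting on the $s$-subsets of an $n$-set. The group is known to contain the alternating group on $\mathrm{Gr}(2,n)$ [BMS], and for *simple* problems, in which all but two partitions are single boxes (see [SW, SY]). It is doubly transitive on $\mathrm{Gr}(3,n)$, and for *special* problems, in which every partition is a single row [SW].

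Wreath products appeared in the study of $\mathrm{Gr}(4,8)$ and $\mathrm{Gr}(4,9)$ [SW, MSW] and in [SWY]. These works and the survey [SY] pose the problem of classifying Schubert Galois groups, and they anticipate the shape of the answer. The group remained undetermined even on $\mathrm{Gr}(2,n)$.

Attach to $\boldsymbol\lambda$ the space $\mathbb C^r$ with general chains of subspaces $W_{j1}\subseteq\dots\subseteq W_{jk}$ of codimensions $\lambda^j_1,\dots,\lambda^j_k$. If $c(\boldsymbol\lambda)>0$, this configuration is semistable:
$$\sum_{j,i}\operatorname{codim}_U(U\cap W_{ji})\ \ge\ k\dim U\qquad\text{for every subspace }U.$$
Its Jordan–Hölder factors correspond to smaller Schubert problems of $k$-planes. This gives the *stable decomposition* of Derksen and Weyman [DW3],
$$\boldsymbol\lambda=s_1\boldsymbol\lambda_1+\dots+s_l\boldsymbol\lambda_l .$$
Here partitions are added row by row, and the terms are ordered as in (F4) below.

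**Theorem A.** *Let $c(\boldsymbol\lambda)>0$ and put $n_i=c(\boldsymbol\lambda_i)+s_i-1$. As a permutation group,*
$$\mathrm{Gal}(\boldsymbol\lambda)\ \cong\ \mathfrak S_{n_1}^{(s_1)}\wr\mathfrak S_{n_2}^{(s_2)}\wr\dots\wr\mathfrak S_{n_l}^{(s_l)} .$$
*Conversely, every iterated wreath product of groups $\mathfrak S_n^{(s)}$ is the Galois group of a Schubert problem.*

Wreath products carry their imprimitive action, and $\mathfrak S_n^{(n)}$ is the trivial group.

**Corollary.**

1. *A doubly transitive Schubert Galois group is the full symmetric group.*
2. *The group is the full symmetric group for all problems on $\mathrm{Gr}(2,n)$ and $\mathrm{Gr}(3,n)$, and for all simple and all special problems.*
3. *The problem is solvable by radicals if and only if $n_i\le4$ whenever $c(\boldsymbol\lambda_i)>1$.*
4. *The Galois groups over $\mathbb Q$ and over $\mathbb C$ coincide.*

Statement 1 is the dichotomy proposed in [MSW, SY]. Statement 4 is conjectured in [MSW].

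### 1.2 Stretched coefficients

The function $P(t)=c^{t\nu}_{t\lambda,t\mu}$ is a polynomial [DW2]. Its degree is the dimension of the polytope of honeycombs with the given boundary. King, Tollu and Toumazet [KTT] conjectured that each value $c=P(1)$ allows only finitely many polynomials $P$, and they predicted the list for $c\le3$.

The case $c=0$ is the saturation theorem [KT], and $c=1$ is Fulton's conjecture [KTW]. The case $c=2$ is due to Ikenmeyer [Ik], with a quiver version by Sherman [Sh]. For Kostka numbers, Garber, Pak and Slonim [GPS] recently proved finiteness and the case $c=3$, after Prasad [Pr] treated $c=3$ for rectangular shapes. They record both statements as open for LR coefficients.

**Theorem B.** *Let $P$ be a stretched LR polynomial with $c=P(1)\ge2$ and $d=\deg P$.*

1. *We have $2c\ \ge\ d+1+\sqrt{5(d-1)}$, and equality occurs for infinitely many $c$. If $c\le5$, then $d\le c-1$.*
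2. *For each $c$ there are only finitely many such polynomials.*
3. *If $c=3$, then $P(t)=2t+1$ or $P(t)=(t+1)(t+2)/2$.*

### 1.3 Method

Both theorems concern the divisor of pairs $(V,W)$ of quiver representations with $\mathrm{Hom}(V,W)\neq0$. Its role as a ramification divisor, and the method of counting homomorphisms by rank, come from Schofield [Sc2], Belkale [Be], Belkale–Kumar–Ressayre [BKR] and Sherman [Sh].

The new ingredient is Lemma 3.2. It limits how many pairs of solutions can collide at once, which produces transpositions in the Galois group. It also controls the singularities of the divisor, which leads to the bound on $d$.

## 2. Quivers

We work over $\mathbb C$. Let $Q$ be a finite quiver without oriented cycles. The group $G_\alpha=\prod_i\mathrm{GL}(\alpha_i)$ acts on the space $\mathrm{Rep}(\alpha)$ of representations of dimension vector $\alpha$.

For representations $V,W$, the map
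$$d^V_W:\bigoplus_i\mathrm{Hom}(V_i,W_i)\to\bigoplus_{x:i\to j}\mathrm{Hom}(V_i,W_j),\qquad f\mapsto(W_xf_i-f_jV_x)$$
has kernel $\mathrm{Hom}(V,W)$ and cokernel $\mathrm{Ext}(V,W)$. The Euler form $\langle V,W\rangle=\dim\mathrm{Hom}(V,W)-\dim\mathrm{Ext}(V,W)$ depends only on the dimension vectors. The functor $\mathrm{Ext}$ is right exact in each variable.

Write $V\perp W$ if $\mathrm{Hom}(V,W)=\mathrm{Ext}(V,W)=0$, and $\alpha\perp\beta$ if this holds for general $V,W$ of these dimensions. When $\langle V,W\rangle=0$, put $\theta(V,W)=\det d^V_W$. This function is multiplicative in short exact sequences whenever the factors are defined. Reversing the arrows and dualizing exchanges the roles of $V$ and $W$.

We use the following known facts.

**(F1) Moduli** [Ki]. Let $\sigma$ be an integral linear form on dimension vectors. A representation $W$ is *$\sigma$-semistable* if $\sigma(W)=0$ and $\sigma\ge0$ on all its quotients. These representations form an abelian category, whose simple objects are called *stable*. Two of them are *S-equivalent* if they have the same stable factors.

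The S-equivalence classes of dimension $\beta$ are the points of an irreducible normal projective variety $M=\mathrm{Rep}(\beta)^{ss}/\!/G_\beta$. It has an ample line bundle $L$ such that $H^0(L^t)$ is the space of semi-invariant polynomials of weight $t\sigma$. If stable points exist, then $\dim M=1-\langle\beta,\beta\rangle$. The variety $M$ is unirational with rational singularities [Bo]. Hence $H^i(\mathcal O_M)=0$ for $i>0$, and $H^i(L^{-1})=0$ for $i\ne\dim M$.

When $\langle\alpha,\beta\rangle=0$, put $X=\mathrm{Rep}(\alpha)$ and $Y=\mathrm{Rep}(\beta)$.

- On $Y$ we use the weight $\langle\alpha,\cdot\rangle$ and say *$\alpha$-semistable*. The polarized moduli space is $(M(\alpha,\beta),L)$. We call $\beta$ *$\alpha$-stable* if a general $W\in Y$ is.
- On $X$ we use the weight $-\langle\cdot,\beta\rangle$. Thus $V\in X^{ss}$ means $\langle K,\beta\rangle\ge0$ for all $K\subseteq V$. The polarized moduli space is $(M',L')$.

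**(F2) General representations** [Sc2]. A general representation of dimension $\mathbf a+\mathbf c$ has a subrepresentation of dimension $\mathbf a$ if and only if every one does. This holds if and only if $\mathrm{Ext}(K,C)=0$ for general $K,C$ of dimensions $\mathbf a,\mathbf c$. It then also holds for $n\mathbf a,n\mathbf c$.

**(F3) Semi-invariants** [DW1]. The functions $\theta(V,\cdot)$ span all semi-invariants on $Y$, and those with $V\in X$ span $H^0(L)$. The dual statements hold on $X$. In particular, $V\in X^{ss}$ if and only if $V\perp W'$ for some $W'$ of dimension $n\beta$, $n\ge1$.

The spaces $H^0(L)$ and $H^0(L')$ have the same dimension, written $\alpha\circ\beta$. It equals the number of $\alpha$-dimensional subrepresentations of a general representation of dimension $\alpha+\beta$ [DSW]. It equals $1$ if and only if $M(\alpha,\beta)$ is a point. This is Fulton's conjecture for quivers [DW3].

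**(F4) Stable decomposition** [DW3, §3]. Let $\alpha\perp\beta$. Suppose a general $W\in Y$ has $s_i$ stable factors of dimension $\beta_i$, where $\beta_1,\dots,\beta_l$ are distinct. They can be ordered so that $\beta_i\perp\beta_j$ for $i<j$, and we fix any such order. If $\langle\beta_i,\beta_i\rangle<0$, then $s_i=1$. Moreover
$$M(\alpha,\beta)=\prod_i\mathrm{Sym}^{s_i}M(\alpha,\beta_i),\qquad \alpha\circ\beta=\prod_i\binom{\alpha\circ\beta_i+s_i-1}{s_i}.\tag{1}$$

Call $\beta_i$, and a stable representation of that dimension, *rigid* if $\langle\beta_i,\beta_i\rangle=1$. By (F1) and (F3), this is equivalent to $\alpha\circ\beta_i=1$. If $\langle\beta_i,\beta_i\rangle\ge0$, a general representation of dimension $s\beta_i$ is a direct sum of $s$ general ones of dimension $\beta_i$.

By (F2), a general $W$ is an iterated extension of general representations of dimensions $s_i\beta_i$, with $s_1\beta_1$ at the bottom. Its nonrigid stable factors are pairwise nonisomorphic.

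## 3. Positive pairs

Call a pair $(V,W)$ *positive* if $\langle K,C\rangle\ge0$ for every subrepresentation $K$ of $V$ and every quotient $C$ of $W$. This is an open condition, and it passes to every such pair $(K,C)$.

**Lemma 3.1.** *Let $\langle\alpha,\beta\rangle=0$. There are dense open sets $X^\circ\subseteq X$ and $Y^\circ\subseteq Y$ such that all pairs in $X^{ss}\times Y^\circ$ and in $X^\circ\times Y^{ss}$ are positive.*

*Proof.* Let $Y^\circ$ consist of those $W$ whose quotient dimension vectors all occur for every point of $Y$. Let $K\subseteq V\in X^{ss}$, and let $C$ be a quotient of $W\in Y^\circ$. Choose $W'$ of dimension $n\beta$ with $V\perp W'$. By (F2), $W'$ has a quotient $C'$ of dimension $n\dim C$. Then $\mathrm{Ext}(K,C')=0$, so $\langle K,C\rangle\ge0$. The other statement is dual. ∎

**Lemma 3.2 (key lemma).** *Let $(V,W)$ be positive and $\alpha=\dim V$. Let $K\subseteq V$ and $I\subseteq W$ satisfy $\dim K+\dim I=\alpha$. Put $C=W/I$ and suppose $\langle K,C\rangle=0$. Then $C$ has a quotient $\bar C$ with*
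$$\langle\alpha,\bar C\rangle=0\qquad\text{and}\qquad\mathrm{Ext}(K,C)\cong\mathrm{Ext}(K,\bar C).$$

*Proof.* Suppose a linear form $\tau$ is nonnegative on all quotients of a representation $U$. The identity
$$\tau(U/(U'\cap U''))+\tau(U/(U'+U''))=\tau(U/U')+\tau(U/U'')$$
shows that there is a smallest $U_\tau\subseteq U$ with $\tau(U/U_\tau)=0$. The quotient $U/U_\tau$ is $\tau$-semistable. Every map from $U$ to a $\tau$-semistable representation kills $U_\tau$, since $\tau$ vanishes on its image.

Put $\sigma=\langle K,\cdot\rangle$ and $\rho=\langle\alpha,\cdot\rangle+\sigma$. On quotients of $W$ we have $\rho\ge\sigma\ge0$. The form $\sigma$ is also nonnegative on quotients of $I$, because $\sigma(I/I')=\sigma(W/I')$.

Call $U$ *good* if it is $\sigma$-semistable and $\rho>0$ on all its nonzero quotients. This is an open condition. If $U\ne0$ is good, then $\langle I,U\rangle=\rho(U)-2\sigma(U)>0$. So there is a nonzero map $I/I_\sigma\to U$, and its cokernel is good. By induction, every $\sigma$-stable factor of a good representation is a factor of $I/I_\sigma$.

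Thus the good representations of a given dimension fall into finitely many S-equivalence classes. Since the moduli space is irreducible, we obtain:

> $(*)$ If $U$ is good, every $\sigma$-semistable representation of the same dimension is S-equivalent to $U$.

By positivity and (F3), there is $n\geq1$ such that $K\perp C'$ for general $C'$ of dimension $n\dim C$. Take $C'$ so general that each of its quotient dimension vectors occurs for $C^{\oplus n}$. Then $\rho\ge\sigma\ge0$ on quotients of $C'$.

Put $N'=C'_\rho$. We have $\sigma(N')=0$, so $N'$ is $\sigma$-semistable and $K\perp N'$. By its minimality, $N'$ is good.

Choose $N\subseteq C^{\oplus n}$ with $\dim N=\dim N'$. It is $\sigma$-semistable, so $K\perp N$ by $(*)$. The quotient $C^{\oplus n}/N$ is $\rho$-semistable, so $N\supseteq(C_\rho)^{\oplus n}$. Hence $\mathrm{Hom}(K,C_\rho)=0$.

Finally put $\bar C=C/C_\rho$. Both $\rho$ and $\sigma$ vanish on $\bar C$. Therefore $\langle\alpha,\bar C\rangle=0$ and $\sigma(C_\rho)=0$. It follows that $\mathrm{Ext}(K,C_\rho)=0$, which gives the isomorphism. ∎

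### The scheme of homomorphisms

For arbitrary $\alpha,\beta$, let $\mathcal H(\alpha,\beta)$ be the scheme of triples $(V,W,f)$ with $d^V_W(f)=0$. Counting equations shows that each component has dimension at least
$$e(\alpha,\beta)=\dim\mathrm{Rep}(\alpha)+\dim\mathrm{Rep}(\beta)+\langle\alpha,\beta\rangle .$$

Fix a rank vector $\mathbf b$, and put $\mathbf a=\alpha-\mathbf b$ and $\mathbf c=\beta-\mathbf b$. Consider the open set where a chosen $\mathbf b_i\times\mathbf b_i$ minor of each $f_i$ is invertible. Row and column operations bring $f$ to the form $\mathrm{diag}(1,\varphi)$. In the new bases the equations say
$$V_x=\begin{pmatrix}A_x&F_x\varphi_i\\E_x&K_x\end{pmatrix},\qquad W_x=\begin{pmatrix}A_x&F_x\\\varphi_jE_x&C_x\end{pmatrix},\qquad C_x\varphi_i=\varphi_jK_x .$$
So this open set is the product of $\mathcal H(\mathbf a,\mathbf c)$ with a smooth irreducible variety of dimension $e(\alpha,\beta)-e(\mathbf a,\mathbf c)$.

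The locus $\mathcal H_{\mathbf b}$ where $f$ has rank $\mathbf b$ is given by $\varphi=0$. There $K=\ker f$ and $C=\operatorname{coker}f$ are free coordinates. This locus is a vector bundle over the variety of linear maps of rank $\mathbf b$, so it is irreducible, and
$$\dim\mathcal H_{\mathbf b}=e(\alpha,\beta)-\langle\mathbf a,\mathbf c\rangle.\tag{2}$$
Let $\mathcal H^+$ be the open part of $\mathcal H(\alpha,\beta)$ lying over positive pairs.

**Lemma 3.3.**

(a) *$\mathcal H^+$ is a local complete intersection of pure dimension $e(\alpha,\beta)$. It is singular exactly where $\mathrm{Ext}(\ker f,\operatorname{coker}f)\neq0$. If some pair of dimensions $\alpha,\beta$ is positive, then a general pair has $\mathrm{Ext}(V,W)=0$.*

(b) *Let $\alpha\perp\beta$, and let $D$ be a component of $\{\theta=0\}\subset X\times Y$ meeting $X^{ss}\times Y^{ss}$. Then $D$ dominates both $X$ and $Y$, and $\theta$ vanishes to order one along $D$. A general point of $D$ is a positive pair with $\dim\mathrm{Ext}(V,W)=1$.*

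(c) *Let $\langle\alpha,\beta\rangle=0$. The open part of $\mathcal H^+$ where $W$ is $\alpha$-stable and $f\ne0$ is smooth outside a subset of codimension at least $3$.*

*Proof.* (a) On $\mathcal H^+$ we have $\langle\mathbf a,\mathbf c\rangle\ge0$, so (2) gives the first claim. The tangent space of $\mathcal H(\mathbf a,\mathbf c)$ at $(K,C,0)$ has dimension $e(\mathbf a,\mathbf c)+\dim\mathrm{Ext}(K,C)$, which gives the second. The first claim also forces $\dim\mathrm{Hom}(V,W)\le\langle\alpha,\beta\rangle$ for a general pair, which gives the third.

(b) The divisor $D$ dominates at least one factor, say $X$ by duality. Its general point is positive by Lemma 3.1. By (a), $\mathrm{Hom}(V,W)$ is one-dimensional there, and the corresponding triples are dense in some $\mathcal H_{\mathbf b}$.

Take a general such triple. The coordinate $C$ is independent of $V$, so $(V,C)$ is a general pair. It is positive, so $\mathrm{Ext}(V,C)=0$ by (a). Hence both maps
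$$\mathrm{Ext}(V,V)\to\mathrm{Ext}(V,\operatorname{im}f)\to\mathrm{Ext}(V,W)\cong\mathbb C$$
are onto. Since $d^V_W$ has corank one, their composite is, up to a nonzero scalar, the derivative of $\theta(\cdot,W)$ at $V$. So $\theta$ vanishes simply along $D$, and $D$ is not of the form $X\times D'$. Thus $D$ dominates $Y$.

(c) The stratum $\mathcal H_{\mathbf b}$ has codimension $\langle\mathbf a,\mathbf c\rangle$. If this is $0$, apply Lemma 3.2 with $I=\operatorname{im}f\ne0$. Stability forces $\bar C=0$, so the stratum contains no singular point of our open set. In every other stratum the singular points form a proper closed subset, by (a). By Serre's criterion, our open set is normal.

Suppose its singular locus has codimension $2$ somewhere. Then there is a point with $\langle\mathbf a,\mathbf c\rangle=1$ such that
$$\Delta=\{\mathrm{Ext}\ne0\}\subset\mathrm{Rep}(\mathbf a)\times\mathrm{Rep}(\mathbf c)$$
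contains a prime divisor $\Delta_1$ through $(K,C)$. The homomorphisms form vector bundles over the complement of $\Delta$ and over a dense open subset of $\Delta_1$. Both have dimension at least $e(\mathbf a,\mathbf c)$. Their closures are therefore distinct components of $\mathcal H(\mathbf a,\mathbf c)$ through $(K,C,0)$. This contradicts normality. ∎

## 4. Galois groups

Let $\alpha\perp\beta$ and $\gamma=\alpha+\beta$. Put
$$Z(\alpha,\beta)=\{(R,S):R\in\mathrm{Rep}(\gamma),\ S\subseteq R,\ \dim S=\alpha\}.$$
This is a vector bundle over a product of Grassmannians. The projection $\pi$ to $\mathrm{Rep}(\gamma)$ is proper and generically finite, of degree $\alpha\circ\beta$. Let $\Omega(\alpha,\beta)$ be a general fiber and $\mathrm{Gal}(\alpha,\beta)$ its monodromy group, which is transitive.

Over a standard chart of the Grassmannians, write $R$ in block triangular form. Then $Z(\alpha,\beta)$ is the product of $X\times Y$ with an affine space, the first two coordinates being $S$ and $R/S$. The Jacobian of $\pi$ is $\pm\theta(S,R/S)$. The image of $d\pi$ is the kernel of the surjection
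$$\mathrm{Rep}(\gamma)\to\mathrm{Ext}(R,R)\to\mathrm{Ext}(S,R/S).\tag{3}$$

### 4.1 Collisions of solutions

In the next two lemmas, $B\subset\mathrm{Rep}(\gamma)$ is a prime divisor and $R$ is a general point of $B$.

**Lemma 4.1.** *If $\pi$ is ramified at $S\subseteq R$, then $(S,R/S)$ is a general point of a divisor $D$ as in Lemma 3.3(b). In particular, $S$ is general in $X$ and $R/S$ is general in $Y$. The local monodromy around $B$ is a product of disjoint transpositions, one for each ramified $S$.*

*Proof.* Since $Z(\alpha,\beta)$ is irreducible, the fiber over $R$ is finite. Each of its points is a general point of a divisor mapping onto $B$.

Suppose $K\subseteq S$ has $\langle K,\beta\rangle<0$. By counting equations, the scheme of subrepresentations of $R/K$ has dimension at least $\langle S/K,\beta\rangle>0$ at $S/K$. This contradicts finiteness. So $S\in X^{ss}$, and dually $R/S\in Y^{ss}$. Lemma 3.3(b) now applies. The Jacobian vanishes simply, so the ramification index is $2$. ∎

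**Lemma 4.2.** *If $\pi$ is ramified at $S\subseteq R$ and at $\tilde S\subseteq R$, then there is a subrepresentation $T\supseteq S+\tilde S$ with $\langle\alpha,R/T\rangle=0$ and $\mathrm{Ext}(S,R/T)\ne0$.*

*Proof.* Put $K=S\cap\tilde S$ and $C=R/(S+\tilde S)$, of dimensions $\mathbf a$ and $\mathbf c$.

At both points the image of $d\pi$ is the tangent hyperplane of $B$. By (3), a single nonzero linear form $\psi$ on $\mathrm{Ext}(R,R)$ kills the images of
$$\mathrm{Ext}(R,S),\quad\mathrm{Ext}(R,\tilde S),\quad\mathrm{Ext}(R/S,R),\quad\mathrm{Ext}(R/\tilde S,R).$$
Apply right exactness to $S\oplus\tilde S\twoheadrightarrow S+\tilde S$ and $R/K\hookrightarrow R/S\oplus R/\tilde S$. We find that $\psi$ kills the images of $\mathrm{Ext}(R,S+\tilde S)$ and $\mathrm{Ext}(R/K,R)$. So $\psi$ factors through $\mathrm{Ext}(K,C)$, which is therefore nonzero.

Consider all triples $(R,S,\tilde S)$ with $\dim(S\cap\tilde S)=\mathbf a$. They form a vector bundle over a $G_\gamma$-orbit of pairs of graded subspaces. The orbit has dimension $\sum_i(2\alpha_i\beta_i-\mathbf a_i\mathbf c_i)$, and an arrow $i\to j$ imposes $2\alpha_i\beta_j-\mathbf a_i\mathbf c_j$ independent linear conditions. So this variety is irreducible, of dimension $\dim\mathrm{Rep}(\gamma)-\langle\mathbf a,\mathbf c\rangle$. Every pair $(K,C)$ occurs in it, as direct sums show.

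Our pair $(K,C)$ is positive, because $(S,R/S)$ is. So $\langle\mathbf a,\mathbf c\rangle\ge0$, and by Lemma 3.3(a) the triples with $\mathrm{Ext}(K,C)\ne0$ form a proper closed subset. The image of this subset contains a general point of $B$. Hence $\langle\mathbf a,\mathbf c\rangle=0$.

Apply Lemma 3.2 to $(S,R/S)$ with $I=(S+\tilde S)/S$, and write $\bar C=R/T$. Then $\mathrm{Ext}(S,\bar C)$ maps onto $\mathrm{Ext}(K,\bar C)\neq0$. ∎

**Theorem 4.3.** *If $\beta$ is $\alpha$-stable, then $\mathrm{Gal}(\alpha,\beta)$ is the full symmetric group.*

*Proof.* In Lemma 4.2 the representation $R/S$ is stable, so $T=S=\tilde S$. Every nontrivial local monodromy is thus a transposition. Their conjugates generate the group, because $\mathrm{Rep}(\gamma)$ is simply connected. A transitive group generated by transpositions is symmetric. ∎

### 4.2 Star quivers

A *star* is a quiver whose graph consists of paths, called arms, attached to a central vertex $0$.

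**Lemma 4.4.** *Let $Q$ be a star. If $\beta_i$ and $\beta_j$ are nonrigid terms of a stable decomposition and $i<j$, then $\langle\beta_j,\beta_i\rangle<0$.*

*Proof.* There are no maps between nonisomorphic stable representations, so $\langle\beta_j,\beta_i\rangle\le0$. Suppose it is $0$. Then the quadratic form $\langle v,v\rangle$ is nonpositive on the span of $\beta_i,\beta_j$. It is positive definite on the hyperplane $v_0=0$, so the span is a line. The form vanishes on this line, since $\langle\beta_i,\beta_j\rangle=0$.

A general representation whose dimension is a common multiple of $\beta_i$ and $\beta_j$ is then a sum of stable representations of dimension $\beta_i$, and also of dimension $\beta_j$. This contradicts $\beta_i\ne\beta_j$. ∎

**Theorem 4.5.** *Let $Q$ be a star, let $\beta=\sum_{i=1}^l s_i\beta_i$ be the $\alpha$-stable decomposition, and put $n_i=\alpha\circ\beta_i+s_i-1$. Then*
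$$\mathrm{Gal}(\alpha,\beta)\cong\mathfrak S_{n_1}^{(s_1)}\wr\dots\wr\mathfrak S_{n_l}^{(s_l)}.$$

*Proof.* We use induction on $l$, the case $l=0$ being trivial. Put $\alpha'=\alpha+s_1\beta_1$ and $\beta'=\beta-s_1\beta_1$.

*Step 1: a block system.* For $j>1$ we have $\beta_1\perp\beta_j$. So $\beta_j$ is $\alpha'$-stable, and $\sum_{j>1}s_j\beta_j$ is the $\alpha'$-stable decomposition of $\beta'$. Multiplying by a nonzero semi-invariant shows that $\alpha'\circ\beta_j\ge\alpha\circ\beta_j$.

A general $W\in Y$ has exactly one subrepresentation of dimension $s_1\beta_1$. Indeed, $s_1\beta_1\perp\beta'$, so all such subrepresentations and their quotients are general. They share no stable factor, so each such subrepresentation maps to zero in each such quotient.

We get a monodromy-equivariant map
$$\Omega(\alpha,\beta)\to\Omega(\alpha',\beta'),\qquad S\mapsto S'\supseteq S.$$
Its fiber over $S'$ is the set $\Omega(\alpha,s_1\beta_1)$ of $\alpha$-dimensional subrepresentations of $S'$. Counting with (1) gives $\alpha'\circ\beta_j=\alpha\circ\beta_j$ for $j>1$. By induction, it suffices to prove
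$$\mathrm{Gal}(\alpha,\beta)=\mathfrak S_{n_1}^{(s_1)}\wr\mathrm{Gal}(\alpha',\beta').\tag{4}$$
If $\beta_1$ is rigid, the fibers are points and (4) holds. Assume from now on that it is not.

*Step 2: the case $s_1=1$.* The blocks have $n_1\ge2$ elements. A chart of $Z(\alpha',\beta')$ is the product of $\mathrm{Rep}(\alpha')$ with an affine space. So the stabilizer of a block acts on it as $\mathrm{Gal}(\alpha,\beta_1)$, which is $\mathfrak S_{n_1}$ by Theorem 4.3. It is enough to find a transposition in $\mathrm{Gal}(\alpha,\beta)$. Such an element is supported in one block, and its conjugates generate the product of the symmetric groups of all the blocks.

Since $n_1\ge2$, the map $Z(\alpha,\beta_1)\to\mathrm{Rep}(\alpha')$ has a branch divisor. Let $S'$ be a general point of a component of it, let $S\subseteq S'$ be ramified, and put $W_1=S'/S$. By Lemma 4.1, $S$ and $W_1$ are each general.

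Let $W'$ be general of dimension $\beta'$, and take a general extension $0\to S'\to R\to W'\to0$. We have $S\perp W'$ and $W_1\perp W'$, hence $S'\perp W'$. So $Z(\alpha',\beta')\to\mathrm{Rep}(\gamma)$ is étale at $(R,S')$, and $R$ is a general point of a prime divisor.

Put $W=R/S$. This is a general extension
$$0\to W_1\to W\to W'\to0,\tag{5}$$
and $\theta(S,W)=0$. Thus $S\subseteq R$ is ramified.

Let $\tilde S\subseteq R$ be any ramified point, and take $T$ as in Lemma 4.2. Then $N=T/S\subseteq W$ is $\alpha$-semistable. If $N$ contained $W_1$, then $R/T$ would be a quotient of $W'$, giving $\mathrm{Ext}(S,R/T)=0$. As $W_1$ is stable, it follows that $N\cap W_1=0$. So (5) splits over the image of $N$ in $W'$.

Let $F$ be a nonrigid stable factor of $W'$. It has multiplicity one, so there is a smallest $\alpha$-semistable $N_F\subseteq W'$ having $F$ as a factor. By minimality, $N_F$ maps onto $F$. The kernel has no factor $W_1$, so $\mathrm{Ext}(F,W_1)$ injects into $\mathrm{Ext}(N_F,W_1)$. The former is nonzero by Lemma 4.4, and the latter is a quotient of $\mathrm{Ext}(W',W_1)$. Hence the general extension (5) does not split over $N_F$.

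So all stable factors of $N$ are among the finitely many rigid factors of $W'$. The representation $\tilde S$ is general in $X$ by Lemma 4.1, so it is perpendicular to each of them. Thus $\mathrm{Hom}(\tilde S,T/S)=0$, and $\tilde S=S$. The local monodromy is a transposition, which proves (4).

*Step 3: the case $s=s_1\ge2$.* Now $\beta_1\perp\beta_1$. Put $\alpha''=\alpha+(s-1)\beta_1$ and $\beta''=\beta_1+\beta'$. The $\alpha''$-stable decomposition of $\beta''$ is $\beta_1+\sum_{j>1}s_j\beta_j$. By Step 2,
$$\mathrm{Gal}(\alpha'',\beta'')=\mathfrak S_n\wr\mathrm{Gal}(\alpha',\beta'),\qquad n=\alpha''\circ\beta_1 .$$

For $S\in\Omega(\alpha,\beta)$, the quotient $S'/S$ is a sum of $s$ nonisomorphic stable representations. The kernels of the $s$ projections from $S'$ form an $s$-subset of the block of $\Omega(\alpha'',\beta'')$ over $S'$, and their intersection is $S$. This assignment is injective and equivariant. Since $\mathfrak S_n$ is transitive on $s$-subsets, every $s$-subset of every block occurs. Counting with (1) gives $n=n_1$, and (4) follows. ∎

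### 4.3 Proof of Theorem A

Take the star with arms $(j,1)\to\dots\to(j,k)\to0$ for $1\le j\le m$. Put
$$\alpha_{(j,i)}=i,\qquad\alpha_0=k,\qquad\beta_{(j,i)}=r-\lambda^j_i,\qquad\beta_0=r.\tag{6}$$
Then $\langle\alpha,v\rangle=\sum_{j,i}v_{(j,i)}-(m-1)kv_0$, so $\langle\alpha,\beta\rangle=0$.

A general $R$ gives general chains of subspaces $F_{ji}\subseteq\mathbb C^{k+r}$ of dimensions $r+i-\lambda^j_i$. Its $\alpha$-dimensional subrepresentations correspond to the $k$-planes $H$ with $\dim(H\cap F_{ji})\ge i$, since equality holds by Kleiman transversality. These are the solutions of $\boldsymbol\lambda$. Passing from $R$, or from complete flags, to the chains $F_{ji}$ is generically a fibration with connected fibers. So $\mathrm{Gal}(\boldsymbol\lambda)=\mathrm{Gal}(\alpha,\beta)$.

All arrows of an $\alpha$-semistable representation are injective, since a kernel would destabilize it. So each $\beta_i$ has the form (6) for a Schubert problem $\boldsymbol\lambda_i$. Theorem 4.5 now gives the first statement.

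For the converse, let $\boldsymbol\delta$ consist of four columns of length $a$ on $\mathrm{Gr}(2a,2a+2)$. Its configuration is four general lines in $\mathbb C^2$, which is stable with one modulus, and $c(\boldsymbol\delta)=a+1$. Hence $\mathrm{Gal}(s\boldsymbol\delta)=\mathfrak S_{a+s}^{(s)}$. These are the Derksen–Vakil examples.

It remains to realize $\mathrm{Gal}(\boldsymbol\lambda)\wr\mathrm{Gal}(\boldsymbol\mu)$; compare the compositions in [SWY]. Let $\boldsymbol\mu$ be a problem on $\mathrm{Gr}(k',k'+r')$. Add empty partitions so that both lists are indexed by $0,1,\dots,m$, with $\lambda^0=\mu^0=\emptyset$.

Prepending a full row to one partition and raising $k$ by one does not change the Galois group. Indeed, the new row says that $H$ contains a given line, and one divides by that line. Prepend $k'$ full rows to each of $\lambda^1,\dots,\lambda^m$, and $k+(m-1)k'$ full rows to $\mu^0$. Both problems now have the same $\alpha$. Let $\beta^\lambda,\beta^\mu$ be their dimension vectors.

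In a general representation of dimension $\beta^\lambda+\beta^\mu$, arm $0$ determines an $r$-dimensional subspace $U\subset\mathbb C^{r+r'}$. On arm $j\ge1$, the first $k'$ subspaces have codimension at least $r$ and meet $U$ in zero. The others cut $U$ in codimensions $\lambda^j_1,\lambda^j_2,\dots$. So $U$ defines a subrepresentation of dimension $\beta^\lambda$.

The stable terms of $\beta^\lambda+\beta^\mu$ are therefore those of $\beta^\lambda$ together with those of $\beta^\mu$. The two kinds differ on arm $0$, so every term of the first kind pairs nonpositively with every term of the second. By (F2), $\langle\beta^\lambda,\beta^\mu\rangle\ge0$, so all these pairings vanish. The concatenated order thus satisfies (F4), and the sum of the two problems has Galois group $\mathrm{Gal}(\boldsymbol\lambda)\wr\mathrm{Gal}(\boldsymbol\mu)$. ∎

*Proof of the Corollary.* A wreath product with two nontrivial factors is imprimitive, and $\mathfrak S_n^{(s)}$ is not doubly transitive for $2\le s\le n-2$. This gives 1. It also shows that a Schubert Galois group containing the alternating group is symmetric, so 2 follows from the results quoted in §1.1. Statement 3 is immediate.

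The structures in Steps 1 and 3 are incidence relations defined over $\mathbb Q$. So the Galois group over $\mathbb Q$, which contains the group over $\mathbb C$, lies in the same wreath product. This gives 4. ∎

## 5. The fibers of the theta map

In this section $Q$ is again any quiver without oriented cycles.

**Theorem 5.1.** *Let $\alpha\perp\beta$, and let $\beta$ be $\alpha$-stable. Put $g=h^2(M',L'^{-1})$, which is zero unless $M'$ is a surface. The rational map $W\mapsto[\theta(\cdot,W)]$ from $M(\alpha,\beta)$ to $\mathbb P^{\alpha\circ\beta-1}$ has general fibers of dimension at most $g$. In particular,*
$$\dim M(\alpha,\beta)\le\alpha\circ\beta-1+g .$$

For a representation $N$ with $\langle\alpha,N\rangle=0$ and $\theta(\cdot,N)\not\equiv0$, the maps $d^V_N$ give an exact sequence of $G_\alpha$-equivariant sheaves on $X$:
$$0\to\mathcal E_0(N)\to\mathcal E_1(N)\to\mathcal L_N\to0 .$$
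The functor $N\mapsto\mathcal L_N$ is exact. Each nonzero $\mathcal L_N$ is Cohen–Macaulay, with support of codimension one. Let $\Theta_W\subset X^{ss}$ be the divisor of $\theta(\cdot,W)$.

We will show that $\Theta_W$ has mild singularities and that $\mathcal L_W$ detects deformations of $W$.

**Lemma 5.2.** *In the setting of Theorem 5.1, for general $W$ the scheme $\Theta_W$ is normal. It has rational singularities outside a subset of codimension at least $3$.*

*Proof.* Let $\tilde\Theta\subset\mathbb P(\mathcal E_0(W))|_{X^{ss}}$ be the scheme of pairs $(V,[f])$ with $d^V_Wf=0$. By Lemmas 3.1 and 3.3 and generic smoothness, it is a local complete intersection of the expected dimension $\dim X-1$, smooth outside codimension $3$. In particular, it is normal.

Let $p$ be the projection to $X^{ss}$. Pushing forward the Koszul resolution of $\mathcal O_{\tilde\Theta}$ leaves only its two end terms, joined by the determinant. Thus $Rp_*\mathcal O_{\tilde\Theta}=\mathcal O_{\Theta_W}$. So $\Theta_W$ is normal, and $p$ is a rational resolution away from the image of $\operatorname{Sing}\tilde\Theta$. ∎

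**Lemma 5.3.** *Let $W\in Y$ be $\alpha$-stable with $\theta(\cdot,W)\not\equiv0$. If $0\to W\to\tilde W\to W\to0$ does not split, then $\mathcal L_{\tilde W}\to\mathcal L_W$ has no section over $X^{ss}$.*

*Proof.* We use induction on the number of vertices. Note that $W$ is not rigid, so there are infinitely many nonisomorphic stable representations of dimension $\beta$.

*Case 1: $\alpha_i=0$ for some $i$.* The indecomposable injective $J_i$ satisfies $V\perp J_i$ for all $V\in X$, so it is $\alpha$-semistable. If $\beta_i\neq0$, every stable representation of dimension $\beta$ maps nontrivially to $J_i$. It is then one of the finitely many stable factors of $J_i$, which is impossible. So $\beta_i=0$, and we delete the vertex $i$.

*Case 2: $X\setminus X^{ss}$ contains a prime divisor $\{h=0\}$.* The irreducible polynomial $h$ is semi-invariant. It spans its weight space, because invariant functions on $X^{ss}$ are constant. By (F3), $h=\theta(\cdot,E)$ up to a scalar. By irreducibility we may take $E$ to be $\alpha$-stable. Then $\alpha\circ\dim E=1$, so $E$ is rigid.

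By [Sc1], the category ${}^\perp E=\{V:V\perp E\}$ is the category of representations of a quiver $Q^\natural$ without oriented cycles and with one vertex fewer. Its embedding is exact and preserves $\mathrm{Hom}$ and $\mathrm{Ext}$.

For $N=W$ or $\tilde W$ we have $\mathrm{Hom}(N,E)=\mathrm{Hom}(E,N)=0$. The universal extension
$$0\to E\otimes\mathrm{Ext}(N,E)^*\to N^\natural\to N\to0$$
lies in ${}^\perp E$ and is exact in $N$. We recover $N$ functorially by dividing $N^\natural$ by the images of all maps from $E$. So $\tilde W^\natural$ is a nonsplit self-extension of $W^\natural$. Moreover $W^\natural$ is stable in ${}^\perp E$, since any semistable subobject, or else the corresponding quotient, is a sum of copies of $E$.

The embedding of ${}^\perp E$ is the tensor product with a bimodule that is projective over $Q^\natural$. It therefore defines a morphism $u:X^\natural\to\{h\ne0\}\subset X$, where $X^\natural$ is the representation space of $Q^\natural$ corresponding to $\alpha$. It also preserves $\mathrm{Ext}$ in families. So $u^*\mathcal L_N=u^*\mathcal L_{N^\natural}$ is the sheaf attached to $N^\natural$ on $X^\natural$.

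Let $V$ be the image of a semistable point of $X^\natural$. Then $V\perp U$ for some $U$ of dimension $n\dim W^\natural=n\beta+q\dim E$. The function $\theta(\cdot,U)/h^q$ is a section of $L'^n$, hence a polynomial, and it does not vanish at $V$. So $V\in X^{ss}$. A section over $X^{ss}$ would thus pull back to one over $(X^\natural)^{ss}$, contrary to the induction hypothesis.

*Case 3: all $\alpha_i>0$, and $X\setminus X^{ss}$ has codimension at least $2$.* Put $G=G_\alpha$. Let $\mathcal V$ be the tautological representation on $X$, and let $\mathcal F=\mathcal Hom(\mathcal V_i,\mathcal V_j)$. We make two claims.

(i) The paths from $i$ to $j$ form a basis of $H^0(X^{ss},\mathcal F)^G$.

(ii) $H^1(X^{ss},\mathcal F)^G=0$.

For (i), sections extend to $X$. There they are spanned by paths, by the first fundamental theorem of invariant theory. Distinct paths are independent because all $\alpha_i>0$.

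For (ii) we use a weight argument in the style of Teleman [Te]; see [BBFPR] for its use on quiver moduli. The set $X^{ss}$ is obtained from the affine space $X$ by removing Harder–Narasimhan strata one at a time, each smooth and closed in what remains [Re]. It suffices to show that $H^2_\Sigma(\mathcal F)^G=0$ for each such stratum $\Sigma$. This is clear unless $\Sigma$ has codimension $2$. In that case it is enough to show that the bundles
$$\mathcal F\otimes\det\mathcal N\otimes\mathrm{Sym}^q\mathcal N\qquad(q\ge0)\tag{7}$$
on $\Sigma$ have no nonzero invariant sections, where $\mathcal N$ is the normal bundle.

Let $V\in\Sigma$, let $V'$ be the first step of its Harder–Narasimhan filtration, and put $V''=V/V'$. Since $\mathrm{Hom}(V',V'')=0$, the representations having a subrepresentation of dimension $\dim V'$ form a subvariety of codimension $\dim\mathrm{Ext}(V',V'')$. They are all unstable, so this number is at least $2$.

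Let $t\in\mathbb C^*$ act by $t$ on $V'$ and trivially on a graded complement. As $t\to0$, the point $t\cdot V$ tends to $V'\oplus V''\in\Sigma$. The normal space there maps onto $\mathrm{Ext}(V',V'')$, so it equals that space and has weight $-1$. The weights of $\mathcal F$ are at most $1$. Hence all weights of (7) at the limit are negative, and an invariant section must vanish at $V$. This proves (ii).

Now suppose a section $\mathcal L_W\to\mathcal L_{\tilde W}$ exists over $X^{ss}$. By the Reynolds operator we may take it to be equivariant. By (ii), it lifts to an equivariant map of complexes $\mathcal E_\bullet(W)\to\mathcal E_\bullet(\tilde W)$.

The complex $\mathcal E_\bullet(N)$ is obtained by applying $\mathrm{Hom}_Q(\mathcal V,\cdot)$ to the standard injective resolution of $N$. By (i), this functor is fully faithful from injectives to equivariant bundles on $X^{ss}$. So the section comes from a map $W\to\tilde W$. Full faithfulness also shows that $\mathcal L_W|_{X^{ss}}\ne0$. Therefore the composite $W\to\tilde W\to W$ is nonzero, hence invertible. This splits the extension, a contradiction. ∎

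*Proof of Theorem 5.1.* Shrink $Y$ to an invariant open set of stable points satisfying Lemma 5.2. Let $F$ be the smooth locus of a component of a general fiber of $W\mapsto[\theta(\cdot,W)]$. All $W\in F$ have the same divisor $\Theta=\Theta_W$. The sheaves $\mathcal L_W$ form a sheaf $\mathcal L$ on $\Theta\times F$. It is invertible on $\Theta^{sm}\times F$, where $d^V_W$ has corank one.

A two-dimensional rational singularity has finite class group [Li]. By Lemma 5.2, some power $\mathcal L^q$ therefore extends from $\Theta^{sm}\times F$ to an equivariant line bundle outside codimension $3$. For general $W\in F$, it is defined along an invariant open set $U\subseteq\Theta\times\{W\}$ whose complement has codimension at least $3$.

As $\Theta$ is Cohen–Macaulay, $H^1(U,\mathcal O)=H^1(\Theta,\mathcal O)$. The first-order deformations of $\mathcal L^q$ give a linear map
$$\kappa:T_WF\to H^1(\Theta,\mathcal O)^{G_\alpha}.$$
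By the ideal sequence of $\Theta$ and (F1), the target embeds in $H^2(M',L'^{-1})$. So it has dimension at most $g$.

Suppose $\kappa(v)=0$, and let $\tilde W$ be the self-extension of $W$ defined by $v$. On $\Theta^{sm}$ the deformation of $\mathcal L^q$ is trivial, and hence so is that of $\mathcal L$. Thus $\mathcal L_{\tilde W}\to\mathcal L_W$ splits there. The splitting extends to $\Theta$, since both sheaves are Cohen–Macaulay and $\Theta$ is normal. By Lemma 5.3, $\tilde W$ splits, so $v$ is tangent to the orbit of $W$. Therefore $\dim F-\dim(G_\beta W)\le g$. ∎

## 6. Proof of Theorem B

Apply (6) to the Schubert problem $(\lambda,\mu,\nu^\vee)$, where $\nu^\vee$ is the complement of $\nu$ in a rectangle. Stretching the partitions by $t$ replaces $\beta$ by $t\beta$, so $P(t)=\alpha\circ t\beta$. Reverse the arrows and exchange the names of $\alpha$ and $\beta$. Then
$$P(t)=h^0(M(\alpha,\beta),L^t),\qquad c=\alpha\circ\beta,\qquad d=\dim M(\alpha,\beta)\ge1,$$
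for a star with three arms.

### 6.1 Line bundles and surfaces

Let $M=Y^{ss}/\!/G_\beta$ be any moduli space as in (F1).

**Lemma 6.1.** *The section ring of any line bundle on $M$ is the ring of semi-invariants on $Y$ of weights $t\chi$, $t\ge0$, for some $\chi$. The semiample line bundles on $M$ form a finitely generated monoid.*

*Proof.* A line bundle pulls back to the equivariant line bundle on $Y^{ss}$ given by some weight $\chi$. Let $h$ define the divisorial part of $Y\setminus Y^{ss}$. The section ring is $\bigoplus_t\mathbb C[Y][1/h]_{t\chi}$, which is finitely generated. Adding a large multiple of the weight of $h$ to $\chi$ does not change the line bundle, and it makes all the generators polynomial. This proves the first claim.

The semiample bundles are therefore those given by weights $\chi$ that descend to $M$ and make every point of $Y^{ss}$ semistable for $\chi$. These weights are the points of a lattice in a rational polyhedral cone. Gordan's lemma gives the second claim. ∎

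**Lemma 6.2.** *If $\dim M=2$, then $M$ is a smooth del Pezzo surface with $K_M^2\ge5$.*

*Proof.* One-dimensional moduli spaces are normal and unirational, hence equal to $\mathbb P^1$. By (1), $M$ is therefore $\mathbb P^2$, or $\mathbb P^1\times\mathbb P^1$, or a moduli space with stable points. In the last case, Luna's slice theorem shows that $M$ is étale locally an affine quiver quotient containing simple representations. Such quotients are smooth in dimension two [BLV]. So $M$ is a smooth rational surface.

Let $\Gamma\subset M$ be an irreducible curve with $\Gamma^2<0$, and let $A$ be ample. The divisor $(-\Gamma^2)A+(A\cdot\Gamma)\Gamma$ is nef and big, and $\Gamma$ is the only curve on which it has degree zero. Its section ring is finitely generated, so it is semiample by Zariski's theorem. It contracts $\Gamma$, and the image is a quiver moduli surface by Lemma 6.1. That surface is smooth, so $\Gamma$ is a $(-1)$-curve.

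Thus $M$ has no curve of self-intersection at most $-2$. It is either a del Pezzo surface of degree at least $5$, or it maps birationally onto a del Pezzo surface of degree $4$. In the second case, Lemma 6.1 makes the anticanonical ring of the quartic surface a direct summand of a polynomial ring. Mallory [Ma, Cor. 5.4] proved that this is impossible. ∎

### 6.2 Parts 1 and 3

**The bound.** Suppose first that $\beta$ is $\alpha$-stable. If $g=0$, then $d\le c-1$ by Theorem 5.1. This implies the inequality, because $(d+1)^2\ge5(d-1)$.

If $g>0$, then $M'$ is a surface as in Lemma 6.2. Write $K=K_{M'}$. Riemann–Roch and Kodaira vanishing give
$$c=1+\tfrac12(L'^2-K\cdot L'),\qquad g=h^0(K+L')=1+\tfrac12(L'^2+K\cdot L').$$
Hence $d\le c-1+g=L'^2+1$. The Hodge index theorem gives $-K\cdot L'\ge\sqrt{5L'^2}$. So
$$2c=2+L'^2-K\cdot L'\ \ge\ d+1+\sqrt{5(d-1)} .$$
Also $K+L'$ is effective, so $c\ge h^0(-K)\ge6$.

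For general $\beta$, use (1) to write $d=\sum d_i$ and $c=\prod c_i$ over the nonrigid terms, where each $c_i\ge2$. If $s_i>1$, then $d_i=s_i\le c_i-1$. So each pair $(c_i,d_i)$ satisfies the bounds in part 1, and in particular $d_i\le2c_i-3$. If there is only one nonrigid term, we are done. Otherwise the inequality $(2c_1-3)+(2c_2-3)\le c_1c_2-2$ and induction give $d\le c-2$.

**Sharpness.** For $n\ge1$, take
$$\nu=(5^{2n},4^{2n},3^{2n},2^{2n},1^{2n}),\qquad\lambda=(4^{2n},3^{2n},2^{2n},1^{2n}),\qquad\mu=(2^{5n}).$$
The skew shape $\nu/\lambda$ consists of five disconnected columns of length $2n$. Conjugating the partitions gives
$$c=\dim\big((\mathrm{Sym}^{2n}\mathbb C^2)^{\otimes5}\big)^{\mathrm{SL}_2}=1+\tfrac52n(n+1).$$

By Borel–Weil, $P$ is the Hilbert function of $\mathrm{Gr}(2n,5n)^5/\!/\mathrm{SL}_{5n}$ with the symmetric polarization. The vector $(5n;2n,\dots,2n)$ lies in the fundamental region of the five-subspace quiver and has negative Euler form, so it is a Schur root [Ka]. It is therefore stable for the canonical weight [Sc2], which is the symmetric one. Hence $d=5\cdot6n^2-(25n^2-1)=5n^2+1$, and equality holds.

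**Part 3.** If $c=3$, then $d\le2$. If $d=1$, then $(M,L)=(\mathbb P^1,\mathcal O(2))$ and $P(t)=2t+1$. If $d=2$, Lemma 6.2 gives $L^2-K_M\cdot L=4$ and $-K_M\cdot L\ge\sqrt{5L^2}$. So $L^2=1$ and $-K_M\cdot L=3$. Riemann–Roch gives $P(t)=(t+1)(t+2)/2$. ∎

### 6.3 Part 2

**Proposition 6.3.** *For each $d$, only finitely many varieties of dimension $d$ occur as moduli spaces of stars with three arms.*

The proof uses the reduction to the fundamental region of Kac and Crawley-Boevey [Ka, CB]. The final count is a case of a finiteness theorem of Oshima [Os].

*Proof.* By (1), we may assume that $\beta$ is $\sigma$-stable and $d=1-\langle\beta,\beta\rangle\ge2$.

*Passing to the preprojective algebra.* Add a reverse arrow $x^*$ for each arrow $x$, and impose the relation $\sum_x[x,x^*]=0$. Let $\mathfrak M_\sigma(\beta)$ be the reduced moduli space of $\sigma$-semistable modules of dimension $\beta$ over this algebra. Let $\mathbb C^*$ act by scaling the arrows $x^*$.

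The equations $x^*=0$ embed $M$ as a closed subvariety of the fixed locus. Consider the open set where the underlying representation of $Q$ is stable. That representation has only scalar automorphisms, so every fixed point in this open set has $x^*=0$. Hence $M$ is an irreducible component of the fixed locus.

*Reflections.* Let $(\cdot,\cdot)$ be the symmetrized Euler form, $\varepsilon_i$ the simple dimension vectors, and $r_i$ the corresponding reflections. If $\sigma(\varepsilon_i)\ne0$, the reflection functor gives an isomorphism
$$\mathfrak M_\sigma(\beta)\cong\mathfrak M_{r_i\sigma}(r_i\beta)$$
that preserves stability [SeY]. In the complex $V_i\to\bigoplus_{j\sim i}V_j\to V_i$, this functor replaces $V_i$ by the cokernel of the first map or the kernel of the second. It keeps the induced endomorphism of $\bigoplus_{j\sim i}V_j$. It therefore commutes with the action of $\mathbb C^*$.

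Suppose $(\beta,\varepsilon_i)>0$. Then the middle term of that complex has dimension less than $2\beta_i$. So the simple module at $i$ is a submodule or a quotient of every module of dimension $\beta$. Since stable modules exist, $\sigma(\varepsilon_i)\ne0$. We may thus reflect, which lowers $\beta_i$ and preserves $\langle\beta,\beta\rangle$. After finitely many steps, $(\beta,\varepsilon_i)\le0$ for all $i$.

*Bounding the dimension vector.* Put $n=\beta_0$, which is positive because $\langle\beta,\beta\rangle<0$. Along arm $j$, read outward from the center and followed by a zero, the entries of $\beta$ form a convex sequence. The successive drops $p^j_1\ge p^j_2\ge\cdots$ therefore form a partition of $n$. The condition at the center says $\sum_jp^j_1\le n$.

We have $2\langle\beta,\beta\rangle=\sum_{j,i}(p^j_i)^2-n^2$, so
$$2d-2=n\Big(n-\sum_jp^j_1\Big)+\sum_{j,i}p^j_i\,(p^j_1-p^j_i).$$
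All terms on the right are nonnegative.

Suppose $n>2d-2$. Then $n=\sum_jp^j_1$. At least one arm has unequal nonzero drops, since $d\geq2$, and every such arm has $p^j_1\le2d-1$. On the other arms, of which there are at most two, $p^j_1$ divides $n$. These contribute less than $n$ to the sum, hence at most $n/2+n/3$. So $n\le18(2d-1)$.

Thus there are finitely many possibilities for $\beta$ and its oriented support. Each has finitely many possible semistable loci. This gives finitely many varieties $\mathfrak M_\sigma(\beta)$ with a $\mathbb C^*$-action, each with finitely many fixed components. ∎

Now fix $c$. By part 1 and Proposition 6.3, there are finitely many possibilities for $M$. It remains to show that each $M$ carries only finitely many ample line bundles with $h^0=c$.

Let $A_1,\dots,A_u$ generate the monoid in Lemma 6.1, and choose $q$ so that every $A_i^q$ is globally generated. Suppose $L_j=\bigotimes_iA_i^{n_{ji}}$, $j\ge1$, are distinct ample bundles with $h^0(L_j)=c$. After passing to a subsequence, each $n_{ji}$ is nondecreasing in $j$ and constant modulo $q$.

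Since the $L_j$ are distinct, $n_{ji}\to\infty$ for some $i$ with $A_i^q$ nontrivial. As $L_1$ has a nonzero section,
$$h^0(L_j)\ge h^0\big(A_i^{\,n_{ji}-n_{1i}}\big)\to\infty,$$
a contradiction. So there are finitely many pairs $(M,L)$, and hence finitely many polynomials $P$. This completes the proof of Theorem B. ∎
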